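# Every element of $\mathrm{SL}_n(\mathbb Z)$ is a commutator for $n\ge 20$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Every element of a finite nonabelian simple group is a commutator [LOST]. The corresponding question for $\mathrm{SL}_n(\mathbb Z)$, $n\ge3$, has remained open. Ghosh, Meiri and Sarnak [GMS] note how little is known about commutators in arithmetic groups.

The best previous results are bounds on the number of commutators needed. Using the bounded generation theorem of Carter and Keller, Newman [N] obtained $O(\log n)$. Dennis and Vaserstein [DV] obtained six for all sufficiently large $n$, and the companion-matrix method of Vaserstein and Wheland [VW] lowers this to four. We obtain the optimal value.

**Theorem.** *If $n\ge20$, every $A\in\mathrm{SL}_n(\mathbb Z)$ equals $XYX^{-1}Y^{-1}$ for some $X,Y\in\mathrm{SL}_n(\mathbb Z)$.*

The cases $3\le n\le19$ are not settled here.

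Even the $p$-adic statement was open. Shalev [Sha, Conjecture 1.3] conjectured that every element of $\mathrm{SL}_n(\mathbb Z_p)$ is a commutator (with $p>3$ if $n=2$); see [RS] for a recent account. Avni, Gelander, Kassabov and Shalev [AGKS] proved special cases, notably matrices that are nonscalar modulo $p$ when $p>n+1$. Since the commutators form a closed set and $\mathrm{SL}_n(\mathbb Z)$ is dense, we obtain the following.

**Corollary.** *Shalev's conjecture holds for every prime $p$ and every $n\ge20$.*

**Method.** The proof of one auxiliary lemma draws on the *stable range 1.5* principle in Shchedryk's work on matrix factorization [Shc, Definition 1.4, Theorems 2.14 and 2.21]: one unipotent move achieves coprimality to any prescribed nonzero modulus. Lemma 1 iterates this move.

We construct a family of factorizations $A=P^{-1}Q$ on which both characteristic polynomials are affine-linear. When both equal $\chi$, the matrices $P$ and $Q$ are conjugate provided a fixed ideal $(b,t-a)$ has a generator of norm $b$ in $\mathbb Z[t]/(\chi)$. We then choose $\chi$ so that it does.

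Other borrowed ideas are pole placement from control theory, the Latimer–MacDuffee correspondence, the Laffey–Reams choice of a first row [LR], and the use of primitive roots to shorten Euclid's algorithm, as in [Vs].

**Notation.** Let $V=\mathbb Z^n$ and $N=n-1$. Put $k=10$ if $n$ is odd and $k=n/2$ if $n$ is even, so that $k\ge10$ and $n\ge2k$. Put
$$\mathcal T=\bigoplus_{j=1}^{N}\mathbb Zt^j,\qquad \mathcal T'=\bigoplus_{j=1}^{N-k}\mathbb Zt^j,\qquad \mathcal C=1+(-1)^nt^n+\mathcal T .$$
We write $\chi_X=\det(1-tX)$. Thus $\det X=1$ exactly when $\chi_X\in\mathcal C$.

The letters $p,q$ denote primes. A subscript $q$ on a lattice denotes extension of scalars to $\mathbb Z_q$. "Large" means large in terms of all earlier choices.

## 2. Two tools

**Lemma 1.** *Let $H$ be $\mathbb A^r$ or $\mathrm{SL}_r\ltimes\mathbb A^r$. Let $\mathcal J_0$ be a finite set of integer polynomials on $H$ whose common complex zero set has codimension at least $2$. There is $M_0\ge1$ with the following property. For every positive multiple $M$ of $M_0$ and every $h_0\in H(\mathbb Z)$, there is a Zariski dense set of points $h\equiv h_0\pmod M$ such that every common prime divisor of the values $F(h)$, $F\in\mathcal J_0$, divides $M$.*

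*Proof.* Choose elementary one-parameter subgroups with $u_l(\mathbb C)\cdots u_1(\mathbb C)=H(\mathbb C)$. Let $\mathcal J_j$ consist of the coefficients, with respect to $x$, of the polynomials $F(hu_j(x))$ with $F\in\mathcal J_{j-1}$. The zero sets $\mathcal Z_j$ of $\mathcal J_j$ decrease, and $\mathcal Z_l$ is empty. So the ideal generated by $\mathcal J_l$ contains a positive integer $M_0$. Enlarge $M_0$ to be divisible by all primes up to the degrees in $x$ that occur. The conclusion holds for $\mathcal J_l$.

Suppose it holds for $\mathcal J_j$. Take a corresponding point $h$ outside the closure of $\mathcal Z_{j-1}u_j(\mathbb C)$, which is a proper closed subset. The polynomials $F(hu_j(x))$, $F\in\mathcal J_{j-1}$, have no common complex root. Hence their ideal contains an integer $c\ne0$.

For each $q\mid c$ with $q\nmid M$, one of these polynomials is nonzero modulo $q$ and has degree less than $q$. The Chinese remainder theorem gives infinitely many $x\equiv0\pmod M$ for which $hu_j(x)$ works for $\mathcal J_{j-1}$. Descending induction finishes the proof. ∎

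**Lemma 2.** *Let $16\mid v$, $u\equiv3\pmod4$ and $\gcd(u(u-1)/2,v)=1$. Let $e_1,e_2,e_3$ be multiplicatively independent integers, with $e_1$ a quadratic nonresidue modulo every prime $p\equiv u\pmod v$. Then $e_1,e_2,e_3$ generate $\mathbb F_p^\times$ for infinitely many such primes.*

*Proof.* We use two published results.

- Under these hypotheses on $u,v$, there is $\delta>0$ such that $\gg x/\log^2x$ primes $p\le x$ with $p\equiv u\pmod v$ have every prime factor of $(p-1)/2$ larger than $p^{1/4+\delta}$ [HB, Lemma 1].
- The number of primes modulo which $e_1,e_2,e_3$ generate a subgroup of order at most $y$ is $O(y^{4/3})$ [GM, Lemma 2].

For the primes in the first statement, the subgroup has odd index. If it is proper, its order is therefore at most $x^{3/4-\delta}$. This happens for only $O(x^{1-4\delta/3})$ primes. ∎

## 3. A linear family of factorizations

### Two special cases

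If $(A-1)^2=0$, then in a suitable basis $A=\left(\begin{smallmatrix}1_r&C\\0&1\end{smallmatrix}\right)$ with $r\ge n/2$. The companion matrix $X_0$ of $t^r-t^{r-1}+(-1)^r$ has determinant $1$, and $X_0-1$ is invertible over $\mathbb Z$. So $A$ is the commutator of $X_0\oplus1$ and $\left(\begin{smallmatrix}1&(X_0-1)^{-1}C\\0&1\end{smallmatrix}\right)$.

The matrices $\mathrm{diag}(1,-1)$, $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and their product anticommute pairwise. Thus $-1_2$ is the commutator of pairs with determinants $(-1,-1)$, $(-1,1)$ and $(1,-1)$. Direct sums show that $-1$ is a commutator in $\mathrm{SL}_4(\mathbb Z)$ and $\mathrm{SL}_6(\mathbb Z)$, hence in every even dimension at least $4$.

From now on, $A\ne-1$ and $(A-1)^2\ne0$.

### The data

Let $L\ge1$ be the largest integer such that $A\equiv\lambda_0\pmod L$ for an integer scalar $\lambda_0$. Then $\lambda_0^n\equiv1\pmod L$, and $(A-\lambda_0)/L$ is nonscalar modulo every prime. Write $L=m\nu$, where $m$ is the product of the prime powers $p^e\Vert L$ with $\lambda_0\not\equiv1\pmod{p^e}$. Thus $\gcd(m,\nu)=1$ and $A\equiv1\pmod\nu$.

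Call an integer row $f$ *admissible* if $f$ and $f_1=f(A-\lambda_0)/L$ are independent modulo every prime. For such $f$ put
$$W=\ker f,\qquad U=\ker f\cap\ker f_1 .$$
The rows $fA^{-1}$ and $f_1A^{-1}$ span a direct summand containing $f=\lambda_0fA^{-1}+Lf_1A^{-1}$. Hence $fA^{-1}|_W=-L\psi$, where $\psi$ is a primitive functional on $W$ with kernel $AU$.

A basis $w_1,\dots,w_N$ of $W$ is *normalized* if $\psi(w_1)=1$, $\psi(w_j)=0$ for $j>1$, and $\det(e,w_1,\dots,w_N)=1$ whenever $f(e)=1$. The group $H=\mathrm{SL}_{N-1}\ltimes\mathbb A^{N-1}$ acts simply transitively on such bases. A normalized basis defines maps
$$S:AU\to W,\quad Sw_{j+1}=w_j;\qquad Z=SA|_U;\qquad J:W\to\mathcal T,\quad Jw_j=t^j .$$
For any extension $\tilde Z\in\operatorname{End}W$ of $Z$, put
$$K=t\,f_1\operatorname{adj}(1-t\tilde Z):W\to\mathcal T,\qquad T=J^{-1}K,\qquad b_0=\det T .$$
The map $K$ is independent of the extension. The same formula applied to $(\psi,S)$ gives $J$. For $u\in U$,
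$$tKZu=Ku,\qquad tJZu=JAu. \tag{1}$$

Over a field, call a map from a hyperplane into $W$ a *shift* if it has the form $v_{j+1}\mapsto v_j$ for some basis $v_1,\dots,v_N$. This basis is unique up to a common scalar. We have $K=\det(1-t\tilde Z)\sum_i t^{i+1}f_1\tilde Z^i$, so $\ker K$ is the largest $Z$-invariant subspace of $U$. Consequently the following are equivalent:

- $K$ is invertible;
- $Z$ has no eigenvector over the algebraic closure;
- $Z$ is a shift.

In that case a shift basis is $v_j=K^{-1}t^j$.

### The family

For a nonzero integer $\lambda\equiv\lambda_0\pmod m$, put $B=(A-\lambda)/m$. Then $fB=\mu f+\nu f_1$, where $\mu=(\lambda_0-\lambda)/m$. Consider the affine lattice
$$\mathcal F=\{Q\in M_n(\mathbb Z):\ fQ=fB,\ Q|_U=Z\},$$
and always write $P=QA^{-1}$. Then $P|_{AU}=S$ and
$$f(1-mP)=\lambda fA^{-1}. \tag{2}$$

For a matrix $X$ put $K_X=f\operatorname{adj}(1-tX)$. Its constant term is $f$, and
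$$K_X-tK_XX=\chi_Xf,\qquad K_Q|_W=\nu K,\qquad K_P|_W=\lambda\nu J. \tag{3}$$
For $c_1,c_2\in W_{\mathbb Q}$ we have
$$1-t(X+c_1f+c_2fX)=(1+c_2f)\bigl(1-tX-(c_2+tc_1)f\bigr).$$
The determinant of this matrix is $\chi_X-K_Xc_2-tK_Xc_1$.

Given $Q\in\mathcal F$, the members of $\mathcal F$ are the matrices
$$Q'=Q+\nu^{-1}(yf+x\,fB),\qquad x,y\in W,\quad y+\mu x\in\nu W.$$
The determinant formula, together with (2) and (3), gives
$$\chi_{Q'}=\chi_Q-Kx-tKy,\qquad \chi_{P'}=\chi_P-\lambda Jx-(t-m)Jy. \tag{4}$$
Since $\det P'=\det Q'$, the polynomials $Ky$ and $Jy$ have the same coefficient of $t^N$. It vanishes exactly when $y\in ZU$.

Also $Q\equiv\lambda P\pmod m$, so (3) gives
$$Tw_j\equiv\lambda^{j+1}w_j,\qquad \lambda_0b_0\equiv\kappa:=\lambda_0^{n(n-1)/2}\pmod m. \tag{5}$$

Say that $\chi\in\mathcal C_R$ is *attained over* a ring $R$ if $\chi_Q=\chi_P=\chi$ for some $Q\in\mathcal F_R$. Suppose that $\nu$ is invertible in $R$. By (4) there is $Q\in\mathcal F_R$ with $\det Q=1$. Put $y=Zu$ and $x=c-u$ in (4), and use (1). Then $\chi$ is attained exactly when there are $c\in W_R$ and $u\in U_R$ with
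$$Kc=\chi_Q-\chi,\qquad \Theta u=(\lambda-T)c+J^{-1}(\chi_Q-\chi_P). \tag{6}$$
Here
$$\Theta=mZ-A+\lambda=m(Z-B):U\to W.$$

Finally, for a basis $(u_i)$ of $U$, define
$$\zeta_\lambda(x)=\det(x,\Theta u_1,\dots,\Theta u_{N-1}),\qquad \xi_\lambda=\zeta_\lambda\circ(\lambda-T).$$
As a polynomial in $\lambda$, the functional $\xi_\lambda$ has degree $N$ and leading coefficient $\pm f_1$. If $b_0\neq0$, put $\ell_j(\lambda)=\xi_\lambda(K^{-1}t^j)$.

## 4. Models at the primes dividing $m$

Let $p^e\Vert m$. Modulo $p$, put $[j]=\sum_{i=0}^{j-1}\lambda_0^{-i}$ and define a linear operator by $\partial t^j=[j]t^j$.

**Lemma 3.** *There are units $d,\beta\in\mathbb Z_p$, with $d=1$ if $n$ is odd, a polynomial $\chi\in\mathcal C_p$, and a polynomial $g=dt^k+h$ over $\mathbb Z_p$ with $\deg h\le2$ and $h(0)\ne0$, such that:*

*(a) $d^2\chi\equiv\beta\pmod g$;*

*(b) $\chi(\lambda_0t)\equiv\chi(t)$ and $\beta^k\equiv\kappa\pmod{p^e}$;*

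*(c) the subspace $\mathcal D_p=\partial(g\mathcal T')$ of $\mathcal T/p\mathcal T$ has dimension at least $4$, contains a polynomial of degree $N$, and has no common zero in $\mathbb F_p^\times$.*

*Proof.* Modulo $p^e$ we have $\kappa\equiv1$ for odd $n$ and $\kappa\equiv\lambda_0^k$ for even $n$.

*Case 1: $\kappa\equiv1$.* Take $d=\beta=1$, $g=t^k+p^e$ and $\chi=1+(-1)^nt^{n-k}g$.

*Case 2: $\kappa\not\equiv1$, and $p$ is odd or $k$ is even.* For odd $p$, write $\lambda_0=c^2+d^2$ with $d$ a unit and $c\neq0$. For $p=2$, choose the sign with $\pm\lambda_0\equiv1\pmod4$, and write $\pm\lambda_0=c^2+d^2$ with $c\in\{2,4\}$. Take $g=dt^k+c$, $\chi=1+t^n$ and $\beta=c^2+d^2$.

*Case 3: $\kappa\not\equiv1$, $p=2$ and $k$ is odd.* Here $\lambda_0^2\equiv1\pmod{2^e}$. Put $c=\lambda_0-1$, $d=1$, $\beta=\lambda_0$, and
$$g=t^k-(-c)^{(k-1)/2}t+t^2+c=(t^2+c)G(t).$$
Then $G$ is monic of odd degree and $G(0)=1$. Take the even polynomial
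$$\chi=\lambda_0-(t^2+c)(t^2+1)G(t)G(-t).$$

Properties (a) and (b) hold in each case. For (c), no two consecutive $[j]$ vanish and $N-k\ge9$, so $\dim\mathcal D_p\ge4$. Since $\lambda_0^n\equiv1\not\equiv\lambda_0\pmod{p^e}$, we have $[n]=0$. Hence $[N]\neq0$, and $\partial(gt^{N-k})$ has degree $N$.

Finally,
$$\partial(t^ig)=t^i\bigl([i]\,g(t/\lambda_0)+\partial g\bigr).$$
Taking $i=1,2$ shows that a common zero $x\ne0$ would satisfy $g(x/\lambda_0)=\partial g(x)=0$. In every case above, either $g$ or $\partial g$ is a nonzero monomial modulo $p$. (For odd $p$ in Case 2, use $\lambda_0^k\equiv-1$.) So there is no such $x$. ∎

We denote these data by $d^{(p)},\beta^{(p)},\chi^{(p)},h^{(p)}$.

## 5. Choosing the data

For this paragraph and the next lemma, work over $\mathbb C$. Let $f$ be any row that is not an eigenvector of $A$, define $W,U$ as before, and put $\alpha=A|_U$. Suppose that $Z:U\to W$ and $Z\alpha^{-1}$ are shifts. Scale their bases $(v_j)$ and $(w_j)$ so that $v_N\equiv w_N\pmod{ZU}$, and put
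$$\ell_j(\lambda)=\zeta_\lambda(\lambda v_j-w_j).$$
By the remark after (4), this agrees with the earlier definition up to a common scalar. Call $Z$ *good* if, in addition:

- **(G1)** the polynomials $\ell_j(\lambda)$ have no common root;
- **(G2)** the polynomial $\ell_2(\ell_2\ell_4-\ell_3^2)$ is nonzero.

**Lemma 4.** *There is an admissible integer row $f$ for which some complex normalized basis gives a good $Z$.*

*Proof.* Both conditions are open in the pair $(\alpha,Z)$. For (G1), this uses the nonzero leading coefficient of $\xi_\lambda$. Both are invariant under conjugation by the stabilizer of $U$ in $\mathrm{GL}(W)$. To find a good $Z$, it therefore suffices to satisfy each condition separately, after replacing $\alpha$ by an injective map in its orbit closure.

For generic $f$, this closure contains a diagonalizable $\alpha\in\mathrm{GL}(U)$ with $\alpha\ne1$. To see this, suppose first that the minimal polynomial of $A$ has degree at least $3$. Then $AU\ne U$. Scaling a line complementary to both $U$ and $AU$ degenerates $\alpha$ to its projection into $U$ along that line. This projection is invertible. Its trace varies with the line, so we may take it non-unipotent.

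If the minimal polynomial is quadratic, then $AU=U$, and that polynomial is the characteristic polynomial of $A$ on $V/U$. A unipotent $\alpha$ would force $(A-1)^2=0$, since $\det A=1$. In both cases we finish by degenerating to the semisimple part.

Now let $\alpha v_j=a_jv_j$ for $2\le j\le N$, choose $v_1\notin U$, and put $Zv_{j+1}=v_j$. Then $w_j=c_jv_j$ with $c_j=\prod_{i>j}a_i^{-1}$. Up to a common nonzero constant,
$$\ell_j=m^j(\lambda-c_j)\prod_{i>j}(a_i-\lambda).$$
If $a_N\ne1$, then $\ell_N$ and $\ell_{N-1}$ are coprime, which gives (G1). Failure of (G2) would mean
$$(\lambda-c_2)(\lambda-c_4)(\lambda-a_3)=(\lambda-c_3)^2(\lambda-a_4).$$
This is false if $a_3,a_4\ne1$, because then $c_3\ne c_2,c_4$. It is also false if $a_3$ is the only eigenvalue different from $1$. One of these orderings is available, so good maps exist for generic $f$.

Replacing $f$ by $sf$ does not affect goodness. After rescaling to keep $\psi(w_1)=1$, it multiplies $\det(e,w_1,\dots,w_N)$ by $s^{-n}$. This determinant is nonconstant on the open set of good maps. Hence, for all but finitely many $s$, some good map comes from a normalized basis. The rows $f$ with this property form a dense constructible set, which contains a nonempty open set.

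If all eigenspaces of $A$ have codimension at least $2$, apply Lemma 1 to the $2\times2$ minors of $(f,f_1)$. There is a suitable $f$ modulo each prime, because $(A-\lambda_0)/L$ is nonscalar. This gives an admissible $f$ in the open set.

Otherwise $A=-1+Lxy$ for a primitive column $x$ and a primitive row $y$. Choose a basis with $y=e_1^{\mathsf T}$ and $x\in\langle e_1,e_2\rangle$, and take $f(x)=f(e_3)=1$. This row is admissible and has $\alpha=-1$. The calculation above then shows that every shift is good. ∎

Fix such an $f$.

**Lemma 5.** *There is an integral normalized basis such that $Z$ is good, $b_0$ is prime to $L\cdot n!$, and $\operatorname{coker}T$ is cyclic. It can be chosen so that, for every $p\mid m$ and every $\lambda\equiv\lambda_0\pmod m$,*
$$\mathcal D_p+J(Z-B)U=\mathcal T/p\mathcal T. \tag{7}$$

*Proof.* Over $\mathbb C$, the maps $Z$ with an invariant plane form a cone of codimension at least $2(N-2)-2(N-3)=2$. The map $H\times\mathbb C^\times\to\operatorname{Hom}(U,W)$ given by scaling $Z$ has finite fibres, and its source and target have equal dimension. So the minors of $T$ of size $N-1$ vanish on $H$ in codimension at least $2$.

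The group $H(\mathbb Z)$ surjects onto every finite product of the groups $H(\mathbb F_q)$. By Lemma 1, it suffices to find, modulo each prime, a normalized basis for which $Z$ is a shift and (7) holds where required.

*Primes $q\nmid m$.* Start with any normalized basis. Put $F'_j=\langle w_j,\dots,w_N\rangle$ and $F_j=A^{-1}F'_j$ for $j\ge2$. Choose a flag $G_1\subset\dots\subset G_N=W$ with $G_{j-1}$ complementary to both $F_j$ and $F_j'$. Such a flag exists over any field: choose a hyperplane containing neither $F_N$ nor $F_N'$, intersect, and induct.

Take $y_j,x_j\in G_j$ with $y_j\equiv w_j\pmod{F'_{j+1}}$ and, for $j\geq2$, $x_j\equiv A^{-1}w_j\pmod{F_{j+1}}$. Redefine $Z$ by $Zx_{j+1}=y_j$. Then $S=ZA^{-1}$ satisfies $Sw_{j+1}\equiv w_j\pmod{F'_{j+1}}$, so it comes from the normalized basis $(S^{N-j}w_N)_j$. The map $Z$ is injective and sends $G_j\cap U$ into $G_{j-1}$. It has no eigenvector, so it is a shift.

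*Primes $p\mid m$.* Here $Z=\lambda_0S$ is always a shift, and $B$ has at most $p$ possible reductions. Failure of (7) gives a nonzero functional $\omega$ on $\mathcal T/p\mathcal T$ that kills $\mathcal D_p$ and satisfies
$$\lambda_0\,\omega'J=\omega JB\quad\text{on }U.$$
Here $\omega'(t)=0$ and $\omega'(t^{j+1})=\omega(t^j)$.

By Lemma 3(c), $\omega$ is proportional neither to the top coefficient nor to evaluation at a point of $\mathbb F_p^\times$. Hence $\omega'J\notin\langle\psi,\omega J\rangle$.

Choose the normalized basis uniformly at random. Conditional on $\omega J$, the functional $\omega'J$ is uniform outside that span. For given $\omega$ and $B$, the displayed equation therefore has probability at most $p/(p^N-p^2)$. There are at most $p^{N-4}\cdot p$ pairs $(\omega,B)$, so the total probability of failure is less than $1$. ∎

Fix this basis. Let $\Xi$ be the set of primes $q\nmid m$ that divide $\nu b_0$, or modulo which $\xi_\lambda$ vanishes for some $\lambda$. It is finite by (G1).

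### The integers $d$ and $D$

For $p\mid m$, let $D_p$ be the $p$-part of $mk\,h^{(p)}(0)$.

If $n$ is odd, put $d=1$. If $n$ is even, choose an integer $c\ne0$ with $\ell_2(c^n/b_0)\neq0$. Then choose a large prime $d$ with $d\equiv d^{(p)}\pmod{D_p}$ for all $p\mid m$, and put
$$h^{(d)}=c,\qquad\chi^{(d)}=1+t^n,\qquad\beta^{(d)}=c^2+d^2,\qquad D_d=d^{n+k}.$$

Let $D=\prod_{p\mid md}D_p$. Choose $\beta_0\in\mathbb Z$, $\chi_0\in\mathcal C$ and $h_0\in\mathbb Z[t]$ of degree at most $2$, congruent to the local data modulo each $D_p$. With $g_0=dt^k+h_0$, there is $s_0\in\mathbb Z[t]$ such that
$$d^2\chi_0\equiv\beta_0+s_0g_0\pmod D,\qquad \deg s_0\le n-k. \tag{8}$$

### The integer $\lambda$

Choose $\lambda\ne0$, avoiding the roots of the polynomial in (G2), such that:

- $\lambda b_0\equiv\beta_0^k\pmod{D^2}$;
- $q\mid\lambda$ for every $q\in\Xi$ with $q\nmid b_0$;
- $\lambda\xi_\lambda\not\equiv0\pmod q$ for every $q\mid b_0$.

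The last condition excludes at most $N+1<q$ residues. The first implies $\lambda\equiv\lambda_0\pmod m$, by (5) and Lemma 3(b). For even $n$ it also makes $\ell_2(\lambda)$ a $d$-adic unit.

Put $b=\lambda b_0$. Then $\gcd(b,D)=\gcd(\lambda,b_0)=1$. Every prime dividing $\nu$ divides $\lambda$, and $\xi_\lambda\not\equiv0\pmod q$ whenever $q\nmid m\lambda$.

## 6. The attained polynomials

For $q\mid b_0$, take $Q\in\mathcal F_q$ with determinant $1$. By (3), $K_QV_q$ is an ideal of $\mathbb Z_q[t]/(\chi_Q)$ whose quotient is the cyclic group $\mathcal T_q/KW_q$. The quotient ring is therefore $\mathbb Z_q/b_0$, and $t$ maps to a unit.

Choose an integer $a$ congruent to all these units and to $m$ modulo $\lambda$. Then $\gcd(a,b)=1$. Put
$$\mathfrak c=(b,t-a)\subset\mathbb Z[t].$$
By construction, together with (2) and (4), every $Q\in\mathcal F_q$ satisfies
$$\begin{aligned}&\chi_Q\in\mathfrak c_q\ \text{ and }\ KW_q=\mathcal T_q\cap\mathfrak c_q&&\text{if }q\nmid\lambda,\\&\chi_P\in\mathfrak c_q&&\text{if }q\mid\lambda.\end{aligned} \tag{9}$$

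Since $\xi_\lambda\ne0$, equation (6) shows that the polynomials attained over $\mathbb Q$, or over any $\mathbb Q_q$, form a hyperplane $\{\Lambda=0\}$. The linear part $\Lambda_0$ of the affine function $\Lambda$ is proportional to $\xi_\lambda K^{-1}$. Normalize it so that
$$\Lambda_0(\mathcal T\cap\mathfrak c)=\mathbb Z .$$

**Lemma 6.** *If $q\nmid m$, then $\Lambda$ takes values in $\mathbb Z_q$ on $\mathcal C_q\cap\mathfrak c_q$, and each of its zeros there is attained over $\mathbb Z_q$.*

*Proof.* By (9), the first assertion follows once some polynomial is attained over $\mathbb Z_q$.

Suppose $q\nmid\lambda$. Then $\nu$ is a unit, and both $\xi_\lambda$ and $\zeta_\lambda$ are nonzero modulo $q$. Thus $\Theta U_q=\ker\zeta_\lambda$, and the second equation in (6) has an integral solution $(c,u)$. So some polynomial is attained. If $\chi\in\mathcal C_q\cap\mathfrak c_q$ and $\Lambda(\chi)=0$, solve (6) over $\mathbb Q_q$. Then $c$ is integral by (9), and $u$ is integral because $\Theta$ is split injective.

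Suppose $q\mid\lambda$. If $q\mid\nu$, then $\mu$ is a unit. So in all cases, for each $y\in W_q$, the variable $x$ in (4) ranges over a coset of $\nu W_q$. We have $\chi_{Q'}-\chi_{P'}\in\nu\mathcal T_q$, and $K-\lambda J:W_q\to\mathcal T_q$ is invertible. Hence exactly one $x$ gives $\chi_{Q'}=\chi_{P'}$.

The common polynomial is an affine function of $y$. Its linear part modulo $q$ is the injective map $-(t-m)J$. It belongs to $\mathcal C_q$ exactly when $y$ lies in one coset of $ZU_q$. The attained polynomials therefore form a coset of a direct summand of $\mathcal T_q$ of rank $N-1$. This coset must be all of $\mathcal C_q\cap\{\Lambda=0\}$. ∎

## 7. Making $\mathfrak c$ principal

**Proposition 7.** *There are $g\in\mathfrak c$ of degree $k$ and $\chi_*\in\mathcal C\cap\mathfrak c$ such that:*

*(i) $g\equiv g_0$ and $\chi_*\equiv\chi_0\pmod m$;*

*(ii) for every $\chi\in\chi_*+g\mathcal T'$, multiplication by $g$ on $\mathbb Z[t]/(\chi)$ has determinant $b$;*

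*(iii) $\Lambda_0(g\mathcal T')\not\subset q\mathbb Z$ for every prime $q\nmid m$.*

*Proof.* **Step 1: auxiliary polynomials.** Change $h_0(0)$ modulo $D$ so that
$$\gamma:=h_0(0)=\gamma_0\gamma_1,$$
where $\gamma_0=\gcd(h_0(0),D)$ and $\gamma_1$ is a large prime. Note that $m\gamma_0d^{n+k}$ divides $D$. Put
$$F(x)=d(x+D^2)^k+D^kh_0(x/D)-db.$$
Then $F(\beta_0)\equiv0$ and $F'(\beta_0)\equiv dk\beta_0^{k-1}\pmod{D^2}$. Also $v_p(dk)<v_p(D)$ for every $p\mid D$. By Hensel's lemma and Dirichlet's theorem, there are arbitrarily large primes $\beta$ with
$$D^k\mid F(\beta),\quad\beta\equiv\beta_0\ (\mathrm{mod}\ D),\quad\beta\equiv Da\ (\mathrm{mod}\ b),\quad\beta\equiv d^2\ (\mathrm{mod}\ \gamma_1).$$

For a large such $\beta$, put
$$\sigma=\beta-Dt,\qquad\tau=t+D,\qquad\varepsilon_i=1+z_i\sigma\tau\quad(i=1,2,3),$$
$$E=\varepsilon_1\varepsilon_2\varepsilon_3,\qquad\Omega=t\sigma E .$$
Choose the integers $z_i$ to be multiples of $8d^3D\gamma$ such that the numbers $e_i=\varepsilon_i(0)$ are negatives of distinct large primes. We can also arrange that
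$$\Lambda_0(\Omega t)\Lambda_0(\Omega t^3)\ne\Lambda_0(\Omega t^2)^2. \tag{10}$$
Indeed, the difference is a polynomial in $\beta,z_1,z_2,z_3$. At $z_1=z_2=z_3=0$ its $\beta^2$-coefficient is nonzero, by the choice of $\lambda$. Each successive variable has infinitely many permitted values.

**Step 2: an auxiliary prime.** Consider the primes $r$ satisfying
$$r\equiv-1\ (\mathrm{mod}\ 16D),\quad \gamma r\equiv-dD^k\ (\mathrm{mod}\ E(0)),\quad \gamma D^kr\equiv-db\ (\mathrm{mod}\ \beta). \tag{11}$$
The integers $\gamma+dD^k$ and $\gamma D^k+db$ are nonzero, and the primes $\beta,-e_i$ are large. So this progression satisfies the coprimality hypothesis of Lemma 2.

Since $e_1\equiv1\pmod{8\gamma dD}$ and $e_1<0$, quadratic reciprocity gives
$$\Bigl(\frac{e_1}r\Bigr)=\Bigl(\frac r{-e_1}\Bigr)=\Bigl(\frac{-\gamma dD^k}{-e_1}\Bigr)=-1.$$
By Lemma 2, there are a large prime $r$ satisfying (11) and a product $\varepsilon=\prod\varepsilon_i^{j_i}$, with $j_i\ge0$, such that
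$$\beta\varepsilon(0)\equiv d^2\pmod{\gamma_1r}. \tag{12}$$
The congruence modulo $\gamma_1$ holds for all exponents.

**Step 3: the polynomial $g$.** Put
$$g=d\tau^k+E\cdot\bigl(h_0+D(x_0+x_1t)\bigr)+D\Omega\cdot(y_0+y_1t).$$
The last two terms have degree at most $9<k$, and $g\equiv g_0\pmod D$.

The first two congruences in (11) give an integer $x_0$ with $g(0)=-\gamma r$. The third then gives $\beta\mid F(\beta)+D^{k+1}x_0$. So there is an integer $x_1$ with $F(\beta)+D^k(Dx_0+\beta x_1)=0$. Since $E(\beta/D)=1$, for all integers $y_0,y_1$ we have
$$g(0)=-\gamma r,\qquad D^kg(\beta/D)=db. \tag{13}$$
In particular, $\sigma$ and $g$ belong to $\mathfrak c$.

In the algebra $\mathbb Q[t]/(g)$, the element $\theta=dt$ is integral. Put $R=\mathbb Z[\theta]$. By (13), $\sigma$ has norm $b$.

Modulo $\varepsilon_i$, we have $g\equiv d\tau^k$ and $\tau$ is invertible. So $\varepsilon_i$ is a unit of $R[1/d]$. It also lies in $1+8dR$. Its norm is therefore $1$.

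**Step 4: the polynomial $\chi_*$.** By (8),
$$\rho:=\sigma\varepsilon-d^2\chi_0\in Dd^{-n}R\subset md^k\gamma_0R.$$
We have $R/\theta R=\mathbb Z/d^{k-1}\gamma_0\gamma_1r$. By (12), $\rho$ vanishes modulo $(\theta,\gamma_1r)$. Hence $\rho/(md)\in\theta R$.

Write $\rho=md\,\theta\,w(\theta)$ with $w\in\mathbb Z[t]$ of degree less than $k$, and put
$$\chi_*=\chi_0+mt\,w(dt).$$
Then $d^2\chi_*\equiv\sigma\varepsilon\pmod g$ in $\mathbb Z[1/d][t]$. This proves $\chi_*\in\mathcal C\cap\mathfrak c$ and (i).

For $\chi\in\chi_*+g\mathcal T'$, the leading coefficient is $(-1)^n$. Counting roots with multiplicity,
$$\prod_{\chi(x)=0}g(x)=d^n\prod_{g(x)=0}\chi(x)=d^{n-2k}b=b,$$
since $d=1$ or $n=2k$. This proves (ii) for every choice of $y_0,y_1$.

**Step 5: choosing $y_0,y_1$.** The numbers $\Lambda_0(gt^i)$, $1\le i\le N-k$, are integral affine functions of $(y_0,y_1)$. By (10), they have at most one common complex zero. By Lemma 1, it suffices to show that they do not all vanish identically modulo a prime $q\nmid m$.

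If $q=d$, then $g$ is a nonzero constant modulo $d$, and $\Lambda_0(t^2)$ is a $d$-adic unit. Take $i=2$.

Let $q\nmid D$, and suppose that they all vanish. Fix any $y_0,y_1$. Then $\Lambda_0$ vanishes modulo $q$ on $g\mathcal T'$ and on $\Omega t^j$ for $1\le j\le k$. The image of $\mathfrak c_q$ in $R_q$ is $\sigma R_q$, because it contains $\sigma R_q$ and has the same index. Consequently
$$\phi\longmapsto\Lambda_0(t\phi)\bmod q\qquad(\phi\in\mathfrak c_q,\ \deg\phi<N)$$
descends to a nonzero functional on $\sigma R_q$ that kills $\Omega R_q=t\sigma R_q$.

This forces $q\mid g(0)$, so $q$ is $\gamma_1$ or $r$. Then $\sigma$ is a unit in $R_q$, and $\Lambda_0(t^2)\equiv0\pmod q$. But $\Lambda_0(t^2)\ne0$ was fixed before these large primes were chosen. This contradiction proves (iii). ∎

## 8. Proof of the theorem

### Equal characteristic polynomials

By (4), the equations
$$\chi_Q=\chi_P=\chi_*+gs,\qquad Q\in\mathcal F,\quad s\in\mathcal T', \tag{14}$$
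form a linear system over $\mathbb Z$. By Smith normal form, it suffices to solve it over every $\mathbb Z_q$. For $q\nmid m$, apply Lemma 6 and Proposition 7(iii).

Let $p\mid m$. Since $\nu$ and $b_0$ are units, (4) gives $Q\in\mathcal F_p$ with $\chi_Q=\chi_*$. By Lemma 3(b),
$$\chi_P(t)\equiv\chi_*(t/\lambda)\equiv\chi_*(t)\pmod{m\mathbb Z_p}.$$
Put $m'=m/(1-\lambda^{-1})$. By the definition of $m$, we have $m'\in p\mathbb Z_p$.

In (6), take $\chi=\chi_*+m'gs'$ and $c=-m'K^{-1}(gs')$, with $s'\in\mathcal T'_p$. By (5), $\lambda JK^{-1}t^j\equiv\lambda^{-j}t^j\pmod m$. Apply $J$ to the second equation in (6) and divide by $m$. The result is an integral linear system whose linear part modulo $p$ is
$$(u,s')\longmapsto J(Z-B)u-\partial(gs').$$
This map is surjective by (7). So the system is solvable over $\mathbb Z_p$.

Thus (14) has an integer solution. We obtain $P,Q\in\mathrm{SL}_n(\mathbb Z)$ with $A=P^{-1}Q$ and $\chi_P=\chi_Q=\chi\in\chi_*+g\mathcal T'$.

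### Conjugacy

Put $\mathcal O=\mathbb Z[t]/(\chi)$, in which $t$ is a unit. By (3), the maps $K_P,K_Q:V\to\mathcal O$ are isomorphisms over $\mathbb Q$. Their images are ideals, and they transform $P$ and $Q$, respectively, into multiplication by $t^{-1}$. Define
$$Y=K_Q^{-1}\circ\lambda^{-1}g\circ K_P .$$
Then $YP=QY$. By (3) and Proposition 7(ii),
$$\det Y=\lambda^{-n}\,b\,\lambda^{N}/b_0=1 .$$

It remains to prove that $Y$ is integral, that is, $gK_PV_q\subset\lambda K_QV_q$ for every prime $q$.

If $q\nmid\lambda$, the ideal $K_QV_q$ contains $tg$ by (9). It therefore contains $g$, as required.

If $q\mid\lambda$, then $b_0$ is a unit. So $K_QV_q$ contains $\nu t$, and hence $\nu\mathcal O_q$. Since $A\equiv1\pmod\nu$, both $K_P$ and $K':=fA^{-1}\operatorname{adj}(1-tP)$ are congruent to $K_Q$ modulo $\nu$. Their images therefore lie in $K_QV_q$. By (2) and (3), as maps into $\mathcal O$,
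$$(t-m)K_P=tK_P(1-mP)=\lambda tK'.$$
Since $g\in\mathfrak c_q=(\lambda,t-m)$, the required inclusion follows.

Hence $Y\in\mathrm{SL}_n(\mathbb Z)$, and
$$A=P^{-1}Q=P^{-1}YPY^{-1}.\qquad∎$$
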